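\documentclass[a4paper,10pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\AVR}{\mathsf{AVR}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Hs}{\mathcal{H}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\DD}{\mathsf{D}}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\title{Isoperimetric inequality for minimal submanifolds\\ up to codimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We obtain the Michael--Simon--Sobolev inequality with its sharp constant, and
hence the Euclidean isoperimetric inequality for minimal submanifolds, in
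codimension three and four. In every codimension we obtain the sharp
$L^p$-Sobolev inequality on minimal submanifolds for $p\ge 2$. Both results allow a
free boundary on a convex set with Euclidean volume growth. The proofs disintegrate
the volume of a large ball and then let its radius diverge.
\end{abstract}

\section{Introduction}

This note concerns a classical conjecture: every compact $n$-dimensional minimal
submanifold $\Sigma\subset\R^{n+m}$ satisfies
\begin{equation}\label{E:conjecture}
|\partial\Sigma|\ \ge\ n\,\omega_n^{\frac1n}\,|\Sigma|^{\frac{n-1}{n}},
\end{equation}
where $n\ge2$ and $\omega_n$ is the volume of the unit ball of $\R^n$.

The problem goes back to Carleman \cite{Carleman}, who treated minimal discs.
Surfaces satisfying a connectedness condition on the boundary are covered by
\cite{LSY,Choe}, and area-minimizing submanifolds by Almgren \cite{Almgren}. For
arbitrary minimal submanifolds, \eqref{E:conjecture} holds with a smaller constant by
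the work of Allard \cite{Allard} and Michael--Simon \cite{MS}; see also
\cite{Castillon}.

The decisive advance is due to Brendle. To state it, let $H$ be the mean curvature
vector of $\Sigma$ and, for $m\ge2$, put
$$
c_{n,m}:=\frac{(n+m)\,\omega_{n+m}}{m\,\omega_m}.
$$
This constant is strictly decreasing in $m$, and $c_{n,2}=\omega_n$.

\begin{theorem}[{\cite{Brendle}}]\label{T:Brendle}
Let $\Sigma\subset\R^{n+m}$, $m\ge2$, be a compact $n$-dimensional submanifold,
possibly with boundary. Every smooth $f>0$ on $\Sigma$ satisfies
$$
\int_\Sigma\sqrt{|\nabla f|^2+f^2|H|^2}+\int_{\partial\Sigma}f
\ \ge\ n\,c_{n,m}^{\frac1n}\Big(\int_\Sigma f^{\frac n{n-1}}\Big)^{\frac{n-1}n}.
$$
\end{theorem}

Thus \eqref{E:conjecture} holds for $m\le2$. The same restriction appears in the
optimal transport proof \cite{BrendleEichmair} and in the extensions
\cite{BrendleRicci,LWW,Pham,WuYi}. We are not aware of a proof of
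\eqref{E:conjecture} for any $m\ge3$, even for surfaces in $\R^5$.

The restriction has a simple origin. These arguments compare $\Sigma$ with a
probability measure on the closed unit ball of $\R^{n+m}$. To be sharp, the measure
has to project onto the uniform measure of the unit ball of every $n$-plane. For $m=2$
the uniform measure on the sphere does so, while for $m\ge3$ no positive measure does.

\smallskip
We get around this obstruction with an argument resembling the scheme that Cavalletti and Manini \cite{CM}
introduced for noncompact $\mathsf{MCP}(0,N)$ spaces. They disintegrate the volume of a
ball of radius $R$ along needles adapted to the set under study, apply a
one-dimensional estimate on each needle, and let $R\to\infty$, so that only the
asymptotic volume ratio survives. Our needles are adapted to a submanifold. On each of
them the volume is a \emph{semiconcave} function of the squared radius. This allows us
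to differentiate the volume of the ball twice, where Theorem~\ref{T:Brendle}
differentiates it once, and the extra derivative is worth two codimensions.

Our argument applies equally well inside an open convex set $K\subset\R^N$, $N=n+m$.
We write $B_r$ for the open ball of radius $r$ centred at the origin and set
$$
\AVR_K:=\lim_{r\to\infty}\frac{|K\cap B_r|}{\omega_Nr^N}.
$$
The set $K$ has Euclidean volume growth if $\AVR_K>0$. We denote by
$\Gamma\subset\partial\Sigma$ a free boundary, that is, a portion of $\partial\Sigma$
along which $\Sigma$ meets $\partial K$ orthogonally (Definition~\ref{D:free}). The main
case is $K=\R^N$, where $\AVR_K=1$ and $\Gamma=\emptyset$.

\begin{theorem}\label{T:main1}
Let $n\ge2$ and $m\le4$. Let $K\subset\R^{n+m}$ be an open convex set with Euclidean
volume growth, and let $\Sigma$ be a compact $n$-dimensional submanifold immersed in
$\overline K$, with free boundary $\Gamma$. Every smooth $f\ge0$ on $\Sigma$ satisfies
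\begin{equation}\label{E:main}
\int_\Sigma\sqrt{|\nabla f|^2+f^2|H|^2}+\int_{\partial\Sigma\setminus\Gamma}f
\ \ge\ n\,(\omega_n\AVR_K)^{\frac1n}\Big(\int_\Sigma f^{\frac n{n-1}}\Big)^{\frac{n-1}n},
\end{equation}
and the constant is sharp. If $K=\R^{n+m}$ and $f>0$, equality holds if and only if
$\Sigma$ is a flat round ball and $f$ is constant. In particular,
\eqref{E:conjecture} holds for all minimal submanifolds of codimension at most four.
\end{theorem}

Our second result has no restriction on the codimension. For $1<p<n$ let
$p^*=np/(n-p)$, and let $S_{n,p}$ be the largest constant such that
$\|\nabla f\|_{p}\ge S_{n,p}\|f\|_{p^*}$ for all $f\in C_c^\infty(\R^n)$.

\begin{theorem}\label{T:main2}
Let $K$, $\Sigma$ and $\Gamma$ be as in Theorem~\ref{T:main1}, with $m\ge1$ arbitrary,
and assume $H=0$. If $2\le p<n$, every smooth $f$ vanishing on
$\partial\Sigma\setminus\Gamma$ satisfies
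\begin{equation}\label{E:main2}
\|\nabla f\|_{L^p(\Sigma)}\ \ge\ S_{n,p}\,\AVR_K^{\frac1n}\,\|f\|_{L^{p^*}(\Sigma)},
\end{equation}
and the constant is sharp.
\end{theorem}

We add three remarks.

First, we do not prove \eqref{E:conjecture} for $m\ge5$. In that range we obtain
\eqref{E:main} with $c_{n,m-2}$ in place of $\omega_n$
(Theorem~\ref{T:general}), which improves on Theorem~\ref{T:Brendle}. The sharp
constant would require $m/2$ derivatives. The endpoint of a needle contributes a
negative Dirac mass to the second derivative, and its further derivatives have no sign.

Second, for $K=\R^N$ and $m\le2$, inequality \eqref{E:main2} follows from
Theorem~\ref{T:Brendle} by symmetrization. In arbitrary codimension the closest
results we know are Brendle's sharp logarithmic Sobolev inequality
\cite{BrendleLog} and the inequalities of Balogh, Krist\'aly and Mester \cite{BKM},
whose constants for $p\ge2$ are sharp only asymptotically as $n\to\infty$.

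Third, when $m=0$ and $K$ is a cone, \eqref{E:main} is the inequality of Lions and
Pacella \cite{LP}. Submanifolds with a free boundary \emph{outside} a convex set are
studied in \cite{LWW}.

Section~\ref{S:prelim} fixes the notation, recalls Brendle's potential and proves
the disintegration formula we need. Theorems~\ref{T:main1} and~\ref{T:main2} are proved
in Section~\ref{S:proofs}.

\section{Preliminaries}\label{S:prelim}

Throughout, $\Sigma$ is a smooth compact $n$-manifold, with smooth and possibly empty
boundary, immersed in $\R^N$. A point of $\Sigma$ and its position in $\R^N$ are both
denoted by $x$. We write $g$ for the induced metric, $\nu$ for the outer unit conormal,
$T_x^\perp\Sigma$ for the normal space and $x^T$ for the tangential part of $x$. The
second fundamental form is $\II(X,Y)=(D_XY)^\perp$, and $H=\operatorname{tr}\II$. With
this convention the Hessian on $\Sigma$ of the linear function $\langle z,\cdot\rangle$
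is $\langle\II,z\rangle$.

\subsection{Convex sets and free boundaries}

We choose the origin in $K$. By convexity $r^{-N}|K\cap B_r|$ is non-increasing. Hence
$\AVR_K$ is well defined, it does not depend on the origin, and
\begin{equation}\label{E:BG}
|K\cap B_r|\ge\AVR_K\,|B_r|\qquad\text{for all }r>0.
\end{equation}
Fubini's theorem gives $\AVR_{K\times\R^j}=\AVR_K$.

\begin{definition}\label{D:free}
A relatively open, possibly empty, set $\Gamma\subset\partial\Sigma$ is a \emph{free
boundary} if every $x\in\Gamma$ lies on $\partial K$ and $\langle z-x,\nu(x)\rangle<0$
for all $z\in K$.
\end{definition}

We call a smooth function $\beta:\partial\Sigma\to(0,1]$ \emph{admissible} if $\beta=1$
on $\partial\Sigma\setminus\Gamma$. If $\eta\ge0$ is smooth and vanishes exactly on the
closed set $\partial\Sigma\setminus\Gamma$, the functions $e^{-j\eta}$ are admissible and
decrease to the indicator function of that set.

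\subsection{Brendle's potential}

The next lemma is taken from \cite{Brendle}, where $\beta=1$. It builds on Cabr\'e's
proof \cite{Cabre} of the classical isoperimetric inequality.

\begin{lemma}\label{L:potential}
Let $\Sigma$ be connected, let $\beta$ be admissible, and let $f>0$ be smooth with
\begin{equation}\label{E:normalization}
\int_\Sigma\sqrt{|\nabla f|^2+f^2|H|^2}+\int_{\partial\Sigma}\beta f
=n\int_\Sigma f^{\frac n{n-1}}.
\end{equation}
There is $u\in C^2(\Sigma)$ with $\partial_\nu u=\beta$ such that
\begin{equation}\label{E:trace}
\Delta u(x)-\langle H(x),y\rangle\le n f(x)^{\frac1{n-1}}
\end{equation}
whenever $y\in T_x^\perp\Sigma$ and $|\nabla u(x)|^2+|y|^2<1$. The inequality is strict
unless $\nabla f(x)=0$ and $H(x)=0$.
\end{lemma}

\begin{proof}
Condition \eqref{E:normalization} is the solvability condition for the Neumann problem
$$
\dv(f\nabla u)=nf^{\frac n{n-1}}-\sqrt{|\nabla f|^2+f^2|H|^2},\qquad
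\partial_\nu u=\beta.
$$
The right-hand side is Lipschitz, so $u\in C^2(\Sigma)$ by Schauder theory. Moreover
$$
f\,(\Delta u-\langle H,y\rangle)=nf^{\frac n{n-1}}-|\nabla f+fH|
-\langle\nabla f+fH,\nabla u+y\rangle,
$$
and the claim follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Localization along a submanifold}

Localization splits a measure into pieces supported on convex sets of lower dimension.
It comes from convex geometry \cite{KLS}, and was recast through $L^1$ optimal
transport in \cite{Klartag,CavMon}; that is the version used in \cite{CM}. The
transport with quadratic cost suits a submanifold better. Its fibres are convex, a
familiar fact for transport between spaces of unequal dimension (see \cite{MP}), and we
will cut them into needles afterwards. The map $\Phi$ below and its Jacobian are those
of \cite{Brendle}. In contrast with that paper, we need an exact identity for the
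volume, since we are going to differentiate it twice.

Given $w\in C^2(\Sigma)$ and a bounded open convex set $\Omega\subset\R^N$, define for
$x\in\Sigma$
$$
C_x:=\{z\in\Omega:\ x\text{ minimizes }w-\langle z,\cdot\rangle\text{ on }\Sigma\},
\qquad
J_x(z):=\det\big(\nabla^2w(x)-\langle\II_x,z\rangle\big).
$$

\begin{theorem}\label{T:localization}
Assume $m\ge1$ and $\partial_\nu w(x)>\langle z,\nu(x)\rangle$ for all
$x\in\partial\Sigma$ and $z\in\Omega$. Then:
\begin{enumerate}
\item $C_x$ is a convex subset of $\nabla w(x)+T_x^\perp\Sigma$, and it is empty if
$x\in\partial\Sigma$.
\item $\nabla^2w(x)-\langle\II_x,z\rangle\ge0$ for $z\in C_x$, and the sets
$F_{x,\lambda}:=\{z\in C_x:J_x(z)\ge\lambda\}$, $\lambda>0$, are convex.
\item There is a Borel set $\Sigma_0\subset\Sigma$ such that, for every Borel function
$\varphi\ge0$,
\begin{equation}\label{E:disintegration}
\int_\Omega\varphi(z)\,dz=\int_{\Sigma_0}\int_{C_x}\varphi\,J_x\,d\Hs^m\,d\vol(x).
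\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
The set $C_x$ is the intersection of $\Omega$ with a family of half-spaces. At a
minimum point on $\partial\Sigma$ the outer conormal derivative would be non-positive,
which the hypothesis excludes. At an interior minimum point the gradient vanishes and
the Hessian is non-negative. Since $\det^{1/n}$ is concave on non-negative symmetric
matrices, this proves (1) and (2).

If $\Sigma$ is embedded, put $\Sigma_0=\Sigma$. In general, fix a continuous injection
$\iota:\Sigma\to\R^k$. Among the finitely many points of $\Sigma$ with a given
position, keep the one for which $(w,\iota)$ is lexicographically least, and let
$\Sigma_0$ be the set of points kept. Its complement is the projection of a
$\sigma$-compact subset of $\Sigma\times\Sigma$, so $\Sigma_0$ is Borel.

Consider the $C^1$ map $\Phi(x,y)=\nabla w(x)+y$ on the normal bundle. In an adapted
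frame its differential is block triangular, with diagonal blocks
$\nabla^2w-\langle\II,y\rangle$ and the identity. Its Jacobian is therefore
$J_x(\Phi(x,y))$ on the Borel set
$$
\mathcal A:=\{(x,y):\ x\in\Sigma_0,\ \Phi(x,y)\in C_x\}.
$$
The convex function $w^*(z)=\max_{x\in\Sigma}(\langle z,x\rangle-w(x))$ is
differentiable at almost every $z\in\Omega$. For such $z$, all maximizers have position
$\nabla w^*(z)$, and so exactly one of them belongs to $\Sigma_0$. Thus almost every
$z\in\Omega$ has exactly one preimage in $\mathcal A$, and \eqref{E:disintegration} is
the area formula.
\end{proof}

\section{Sharp inequalities on submanifolds}\label{S:proofs}

We apply Theorem~\ref{T:localization} to the part of $K$ contained in a large ball.
Let $d:=\max_{x\in\Sigma}|x|$ and $L>0$, and let $u\in C^2(\Sigma)$ satisfy
$\partial_\nu u=L\beta$ with $\beta$ admissible. For $R>d/L$ we take
$$
w_R(x):=R\,u(x)+\tfrac12|x|^2,\qquad \Omega_R:=K\cap B_{LR-d}.
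$$
A point $z\in\Omega_R$ is thus assigned to the minimizers of
$Ru+\frac12|\cdot-z|^2$, as in \cite{BrendleRicci}. On $\partial\Sigma$ we have
$$
\partial_\nu w_R-\langle z,\nu\rangle=RL\beta-\langle z-x,\nu\rangle.
$$
This is positive on $\Gamma$ by Definition~\ref{D:free}. It is positive on
$\partial\Sigma\setminus\Gamma$ because there $\beta=1$ and $|z-x|<LR$.

Since $\nabla w_R=R\nabla u+x^T$, every $z\in C_x$ has the form $z=x+R(\nabla u(x)+y)$
with $y\in T_x^\perp\Sigma$, and then
$$
\nabla^2w_R-\langle\II,z\rangle=g+R\,(\nabla^2u-\langle\II,y\rangle).
$$
This form is non-negative, so the arithmetic--geometric mean inequality bounds its
determinant. We have proved the following.

\begin{proposition}\label{P:largeball}
The conclusions of Theorem~\ref{T:localization} hold for $w_R$ and $\Omega_R$. Every
$z\in C_x$ can be written as $z=x+R(\nabla u(x)+y)$, where $y\in T_x^\perp\Sigma$ and
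$|\nabla u(x)|^2+|y|^2<L^2$, and
\begin{equation}\label{E:jacobian}
0\le J_x(z)^{\frac1n}\le1+\frac Rn\big(\Delta u(x)-\langle H(x),y\rangle\big).
\end{equation}
\end{proposition}

\subsection{The isoperimetric inequality}

We begin with the one-dimensional estimate. For a bounded convex subset $F$ of an
$m$-dimensional affine subspace $P\subset\R^N$, set
$$
V_F(s):=\Hs^m(F\cap B_{\sqrt s}),\qquad s\ge0.
$$
The second part of the next lemma is needed only for the equality case. It involves the
second difference $\DD_hV:=h^{-2}\big(V(1)-2V(1-h)+V(1-2h)\big)$, $0<h<1/2$.

\begin{lemma}\label{L:needle}
Let $m\ge4$.
\begin{enumerate}
\item The function $V_F(s)-\omega_ms^{m/2}$ is concave on $[0,\infty)$.
\item Let $m=4$ and $F\subset B_1$. Then $\DD_hV_F\le\pi^2$. If
$\limsup_{h\to0}\DD_hV_F=\pi^2$, then $F=P\cap B_1\ne\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $F\neq\emptyset$. Let $z_0$ be the point of $\overline F$ closest to the
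origin. For $\alpha$ in the unit sphere $\mathbb S^{m-1}$ of directions of $P$, let
$$
\ell_\alpha:=\max\{t\ge0:\ z_0+t\alpha\in\overline F\}.
$$
The needles are the segments $\{z_0+t\alpha:0\le t\le\ell_\alpha\}$, with density
$t^{m-1}$. Polar coordinates centred at $z_0$ give
$$
V_F(s)=\int_{\mathbb S^{m-1}}v_\alpha(s)\,d\alpha,\qquad
v_\alpha(s):=\int_0^{\ell_\alpha}\chi_{\{|z_0+t\alpha|^2<s\}}\,t^{m-1}\,dt.
$$

Fix $\alpha$ with $\ell_\alpha>0$. The choice of $z_0$ implies
$a:=\langle z_0,\alpha\rangle\ge0$. Hence $s(t):=|z_0|^2+2at+t^2$ is strictly
increasing and $s(t)\ge t^2$. The function $v_\alpha$ is continuous, it vanishes for
$s\le s(0)$, and it is constant for $s\ge s(\ell_\alpha)$. At $s=s(t)$ with
$0<t<\ell_\alpha$,
$$
v_\alpha'=\frac{t^{m-1}}{2(t+a)},\qquad
v_\alpha''=\frac{t^{m-2}\big((m-2)t+(m-1)a\big)}{4(t+a)^3}.
$$
Using $m-1\le2(m-2)$ and $t^2(t+2a)\le(t+a)^3$, we find
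$$
v_\alpha''\le\frac{m-2}4\,t^{m-4}\le\frac{m-2}4\,s^{\frac{m-4}2}
=\Big(\frac{s^{m/2}}m\Big)''.
$$
The derivative $v_\alpha'$ has no jump at $s(0)$, and it jumps downwards at
$s(\ell_\alpha)$. Therefore $v_\alpha(s)-s^{m/2}/m$ is concave on $[0,\infty)$. The
same is true when $\ell_\alpha=0$. Integrating over $\mathbb S^{m-1}$, whose measure is
$m\omega_m$, proves (1).

For $m=4$ we get $\DD_hv_\alpha\le\frac12$. Moreover $\DD_hv_\alpha=0$ unless $\alpha$
belongs to
$$
Q_h:=\{\alpha:\ \ell_\alpha>0,\ |z_0+\ell_\alpha\alpha|^2>1-2h\}.
$$
Hence $\DD_hV_F\le\frac12\Hs^3(Q_h)\le\pi^2$. The sets $Q_h$ decrease as
$h\downarrow0$. If the upper limit equals $\pi^2$, almost every needle is therefore
non-degenerate and reaches $\partial B_1$. The convex set $\overline F$ then contains
$P\cap B_1$, and so does $F$.
\end{proof}

Combining this lemma with Proposition~\ref{P:largeball} gives an inequality in every
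codimension.

\begin{theorem}\label{T:general}
Let $K$, $\Sigma$ and $\Gamma$ be as in Theorem~\ref{T:main1}, but with $m\ge4$. Every
smooth $f\ge0$ satisfies
$$
\int_\Sigma\sqrt{|\nabla f|^2+f^2|H|^2}+\int_{\partial\Sigma\setminus\Gamma}f
\ \ge\ n\,(c_{n,m-2}\AVR_K)^{\frac1n}\Big(\int_\Sigma f^{\frac n{n-1}}\Big)^{\frac{n-1}n}.
$$
\end{theorem}

\begin{proof}
\textbf{Step 1.} Reductions.\\
Replacing $f$ by $f+\delta$ and letting $\delta\to0$, we may assume $f>0$. Since
$t\mapsto t^{(n-1)/n}$ is subadditive, we may assume that $\Sigma$ is connected. It is
also enough to prove the inequality with boundary term $\int_{\partial\Sigma}\beta f$,
for each admissible $\beta$.

The left-hand side is now positive, because a closed submanifold of $\R^N$ cannot be
minimal. After multiplying $f$ by a constant, \eqref{E:normalization} holds, and it
remains to show that
\begin{equation}\label{E:goal}
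\int_\Sigma f^{\frac n{n-1}}\ge c_{n,m-2}\AVR_K.
\end{equation}

\textbf{Step 2.} The estimate at finite radius.\\
Apply Proposition~\ref{P:largeball} with $L=1$ to the function $u$ of
Lemma~\ref{L:potential}. By \eqref{E:trace} and \eqref{E:jacobian},
$$
J_x\le\Lambda_R(x):=\big(1+Rf(x)^{\frac1{n-1}}\big)^n\qquad\text{on }C_x.
$$
Redefine $F_{x,\lambda}$ to be empty for $x\notin\Sigma_0$. For $0\le s\le(R-d)^2$,
the identity \eqref{E:disintegration} and the layer-cake formula give
$$
|K\cap B_{\sqrt s}|=\int_\Sigma\int_0^{\Lambda_R(x)}V_{F_{x,\lambda}}(s)\,d\lambda\,d\vol(x).
$$
Every $F_{x,\lambda}$ is convex. By Lemma~\ref{L:needle}, the function
\begin{equation}\label{E:concaveR}
s\longmapsto|K\cap B_{\sqrt s}|-\omega_m\,s^{\frac m2}\int_\Sigma\Lambda_R
\end{equation}
is therefore concave on $[0,(R-d)^2]$.

\smallskip
\textbf{Step 3.} The scaling limit.\\
Put $s=R^2\sigma$ in \eqref{E:concaveR}, divide by $R^N$ and let $R\to\infty$. Since
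pointwise limits preserve concavity,
$$
\sigma\longmapsto\AVR_K\,\omega_N\,\sigma^{\frac N2}
-\omega_m\,\sigma^{\frac m2}\int_\Sigma f^{\frac n{n-1}}
$$
is concave on $[0,1)$. We differentiate twice and let $\sigma\to1$, which yields
$$
\int_\Sigma f^{\frac n{n-1}}\ge\frac{N(N-2)\,\omega_N}{m(m-2)\,\omega_m}\,\AVR_K.
$$
As $k\omega_k=2\pi\omega_{k-2}$, the fraction equals $c_{n,m-2}$. This is
\eqref{E:goal}.
\end{proof}

Since $c_{n,2}=\omega_n$, the case $m=4$ of Theorem~\ref{T:general} is \eqref{E:main}.
For $m<4$ we replace $K$ by $K\times\R^{4-m}$. This changes neither $\AVR_K$ nor $H$,
and $\Gamma$ remains a free boundary.

\subsection{The equality case}

Let $K=\R^N$. A flat round ball with constant $f$ clearly gives equality in
\eqref{E:main}. Conversely, suppose that equality holds for some $f>0$. We may assume
$m=4$, and strict subadditivity shows that $\Sigma$ is connected. We normalize $f$ by
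\eqref{E:normalization} with $\beta=1$, so that $\int_\Sigma f^{n/(n-1)}=\omega_n$, and
we take $u$ from Lemma~\ref{L:potential}.

Now apply Theorem~\ref{T:localization} to the limit configuration $w=u$, $\Omega=B_1$.
By \eqref{E:trace} and the arithmetic--geometric mean inequality,
\begin{equation}\label{E:limitjacobian}
J_x(\nabla u+y)\le\Big(\frac{\Delta u-\langle H,y\rangle}n\Big)^n\le f^{\frac n{n-1}}
\qquad\text{for }\nabla u+y\in C_x.
\end{equation}
With $F_{x,\lambda}=\emptyset$ for $x\notin\Sigma_0$ as before, we have for
$0\le s\le1$
$$
\omega_{n+4}\,s^{\frac{n+4}2}
=\int_\Sigma\int_0^{f(x)^{n/(n-1)}}V_{F_{x,\lambda}}(s)\,d\lambda\,d\vol(x).
$$
The second derivative of the left-hand side at $s=1$ is $\pi^2\omega_n$. Consequently
$$
\lim_{h\to0}\int_\Sigma\int_0^{f(x)^{n/(n-1)}}
\big(\pi^2-\DD_hV_{F_{x,\lambda}}\big)\,d\lambda\,d\vol(x)=0.
$$
The integrand is non-negative. By Fatou's lemma and Lemma~\ref{L:needle}(2), for almost
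every $x$ and almost every $\lambda<f(x)^{n/(n-1)}$,
$$
F_{x,\lambda}=\big(\nabla u(x)+T_x^\perp\Sigma\big)\cap B_1\ne\emptyset.
$$
For almost every $x$ we thus have $|\nabla u(x)|<1$, and both inequalities in
\eqref{E:limitjacobian} are equalities for all $y$ in an open ball of $T_x^\perp\Sigma$.
It follows that $\nabla f(x)=0$ and that
$\nabla^2u-\langle\II,y\rangle=f^{1/(n-1)}g$ for all these $y$, whence $\II_x=0$.

By continuity, $f$ is constant, $\Sigma$ is immersed in an affine $n$-plane, and
$\nabla u=(x-x_0)/r$ for some point $x_0$ of that plane and some $r>0$. Since
$|\nabla u|\le1$ and $\partial_\nu u=1$, the immersion maps $\Sigma$ into the closed
$n$-ball of centre $x_0$ and radius $r$. It sends the boundary to the boundary and,
being a local diffeomorphism, the interior to the interior. It is therefore a covering
of the ball, and hence a diffeomorphism.

\subsection{The Sobolev inequality in arbitrary codimension}

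We turn to \eqref{E:main2}. The use of Young's inequality follows the Euclidean
argument of \cite{CNV}, and Gaussian weights were applied to submanifolds in
\cite{BrendleLog}. We may assume that $\Sigma$ is connected and $f\not\equiv0$. Set
$$
q:=\frac p{p-1}\le2,\qquad \gamma:=\frac{p(n-1)}{n-p},\qquad
c_0:=\frac{\gamma^p}{p\,((n-1)q)^{p-1}},
$$
$$
X:=\int_\Sigma|f|^{p^*},\qquad Y:=\int_\Sigma|\nabla f|^p,\qquad
A:=\int_{\R^n}(1+|\xi|^q)^{1-n}\,d\xi.
$$
The integral $A$ is finite because $p<n$.

\smallskip
\textbf{Step 1.} A radial weight.\\
As $q\le2$, the function $s\mapsto(1+s^{q/2})^{1-n}$ is completely monotone. By
Bernstein's theorem it equals $\int_0^\infty e^{-\lambda s}\,d\tau(\lambda)$ for a
probability measure $\tau$ on $(0,\infty)$; see \cite[Chapters 1 and 3]{SSV}. For
$z\in\R^N$ and $\kappa>0$ define
$$
\rho(z):=\int_0^\infty\Big(\frac\lambda\pi\Big)^{\frac m2}e^{-\lambda|z|^2}\,d\tau(\lambda),
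\qquad \rho_\kappa(z):=\kappa^{1-n-\frac mq}\rho(\kappa^{-\frac1q}z).
$$
These functions are radially non-increasing, and $\int_{\R^N}\rho=A$. For every
$m$-dimensional linear subspace $\Pi$ and every $\xi\perp\Pi$,
\begin{equation}\label{E:marginal}
\int_{\xi+\Pi}\rho_\kappa\,d\Hs^m=(\kappa+|\xi|^q)^{1-n}.
\end{equation}

\textbf{Step 2.} The potential.\\
Fix $L\ge1$. Since $f=0$ on $\partial\Sigma\setminus\Gamma$, there are an admissible
$\beta$ and $\delta>0$ such that $\phi:=(f^2+\delta^2)^{1/2}$ satisfies
$L\int_{\partial\Sigma}\beta\phi^\gamma\le1/L$. We claim that there exist
$u\in C^2(\Sigma)$ and $\mu\in\R$ with
\begin{equation}\label{E:nonlinear}
\dv(\phi^\gamma\nabla u)=\phi^{p^*}\big(n\mu+\min\{|\nabla u|,L\}^q\big)-c_0|\nabla\phi|^p,
\qquad \partial_\nu u=L\beta.
\end{equation}
Given $v\in C^1(\Sigma)$, replace $\nabla u$ by $\nabla v$ on the right-hand side. There
is a unique $\mu$ for which the resulting linear Neumann problem is solvable; let $Tv$
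be its solution with zero mean. The right-hand side is bounded independently of $v$.
By the $W^{2,r}$ estimates, $T$ is a continuous map of $C^1(\Sigma)$ into a compact
subset of $C^1(\Sigma)$, so it has a fixed point $u$ by Schauder's theorem. The gradient
of $u$ is H\"older continuous, and hence $u\in C^2(\Sigma)$.

Put $\tilde X:=\int_\Sigma\phi^{p^*}\ge X$ and
$Z:=\int_\Sigma\phi^{p^*}\min\{|\nabla u|,L\}^q$. Integrating \eqref{E:nonlinear} and
using $|\nabla\phi|\le|\nabla f|$, we get
\begin{equation}\label{E:balance}
n\mu\tilde X+Z\le c_0Y+\frac1L.
\end{equation}
Since $\gamma-1=p^*/q$, Young's inequality gives
$|\nabla\phi^\gamma|\,|\nabla u|\le(n-1)\phi^{p^*}|\nabla u|^q+c_0|\nabla\phi|^p$.
As $p^*-\gamma=p^*/n$, we deduce that
\begin{equation}\label{E:trace2}
\Delta u\le n\,\phi^{\frac{p^*}n}\big(\mu+|\nabla u|^q\big)
\qquad\text{on }\{|\nabla u|\le L\}.
\end{equation}

\textbf{Step 3.} The scaling limit.\\
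Let $\kappa>0$ with $\kappa\ge\mu$. We use Proposition~\ref{P:largeball} and test
\eqref{E:disintegration} with $\varphi(z)=R^{-N}\rho_\kappa(z/R)$. The left-hand side is
bounded below by \eqref{E:BG} and the layer-cake formula. The right-hand side is bounded
above by \eqref{E:jacobian} with $H=0$, \eqref{E:trace2} and \eqref{E:marginal}. The
outcome is
$$
\AVR_K\int_{B_{L-d/R}}\rho_\kappa\le\int_{\{|\nabla u|\le L\}}
\Big(\frac1R+\phi^{\frac{p^*}n}(\kappa+|\nabla u|^q)\Big)^n
\Big(\kappa+\Big|\nabla u+\frac{x^T}R\Big|^q\Big)^{1-n}d\vol.
$$
Letting $R\to\infty$ and rescaling the integral on the left, we obtain
\begin{equation}\label{E:limit2}
\AVR_K\,\kappa^{1-\frac np}\int_{B_{L\kappa^{-1/q}}}\rho\ \le\ \kappa\tilde X+Z.
\end{equation}

\textbf{Step 4.} Conclusion.\\
If $\mu\le0$, we could let $\kappa\to0$ in \eqref{E:limit2}, and the left-hand side
would diverge. Hence $\mu>0$, and \eqref{E:balance} gives
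$\mu\le\bar\mu:=(c_0Y+1)/(nX)$, a bound independent of $L$. Taking $\kappa=\mu$ and
using \eqref{E:balance} again,
$$
c_0Y+\frac1L\ge(n-1)\mu X+\AVR_K\,\mu^{1-\frac np}\int_{B_{L\bar\mu^{-1/q}}}\rho.
$$
We bound the right-hand side below by its infimum over $\mu>0$, and then let
$L\to\infty$. This gives
\begin{equation}\label{E:final}
c_0Y\ge\inf_{\mu>0}\big\{(n-1)\mu X+\AVR_K\,A\,\mu^{1-\frac np}\big\}
=C\,\AVR_K^{\frac pn}\,X^{\frac p{p^*}},
\end{equation}
where $C$ depends only on $n$ and $p$.

It remains to identify $C$. By Aubin and Talenti \cite{Aubin,Talenti}, the constant
$S_{n,p}$ is attained by $U(\xi)=(1+|\xi|^q)^{-(n-p)/p}$. Let $X_U$ and $Y_U$ be the
corresponding integrals over $\R^n$. A computation with the Beta function gives
$A=\gamma X_U$. Moreover $c_0|\nabla U|^p=(n-1)(q-1)|\xi|^qU^{p^*}$, so that
$$
c_0Y_U=(n-1)(q-1)(A-X_U)=(n-1)X_U+A.
$$
The relation $A=\gamma X_U$ also shows that the convex function
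$\mu\mapsto(n-1)\mu X_U+A\mu^{1-n/p}$ is minimal at $\mu=1$. Thus
$c_0Y_U=CX_U^{p/p^*}$, that is, $C=c_0S_{n,p}^p$. Inequality \eqref{E:final} is
therefore \eqref{E:main2}.

\subsection{Sharpness}

The constants are optimal for every possible value $\theta$ of $\AVR_K$. A convex set
other than $\R^N$ lies in a half-space, so $\theta\in(0,\frac12]\cup\{1\}$. For each such
$\theta$ there is a smooth open convex set $K'\subset\R^n$ containing the origin with
$\AVR_{K'}=\theta$: take the whole space, a half-space, or the convex region bounded by
one sheet of a suitable hyperboloid. Let $K=K'\times\R^m$.

For $R>0$ choose a smooth compact domain $\Sigma\subset\overline{K'}\times\{0\}$ that
contains $\overline{K'}\cap B_{2R}$. It is minimal, and $\Gamma=\partial K'\cap B_{2R}$
is a free boundary. Let $\psi\ge0$ be a smooth radial function supported in the unit
ball of $\R^n$, and put $f(x)=\psi(x/R)$. For every continuous radial function $\zeta$
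with compact support,
$$
\lim_{R\to\infty}R^{-n}\int_{K'}\zeta(x/R)\,dx=\theta\int_{\R^n}\zeta.
$$
Hence, for $1\le p<n$,
$$
\lim_{R\to\infty}\frac{\|\nabla f\|_{L^p(\Sigma)}}{\|f\|_{L^{p^*}(\Sigma)}}
=\theta^{\frac1n}\,\frac{\|\nabla\psi\|_{L^p(\R^n)}}{\|\psi\|_{L^{p^*}(\R^n)}}.
$$
The infimum of the last quotient over all such $\psi$ is $n\omega_n^{1/n}$ for $p=1$ and
$S_{n,p}$ for $p>1$. So neither \eqref{E:main} nor \eqref{E:main2} holds with a larger
constant, and the proofs of Theorems~\ref{T:main1} and~\ref{T:main2} are complete.

\end{document}
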